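# Auerbach's problem on projectively equivalent sections, and the non-central Banach problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a convex body is an ellipsoid if its $k$-dimensional sections through an interior point are all projectively equivalent. This answers Auerbach's Problem 84 of the Scottish Book, in every dimension and without smoothness or symmetry assumptions. We also prove Banach's isometric conjecture for continuous families of hyperplanes that need not have a common point. The main tool is the bundle–degree mechanism of Lu–Yang and Acuaviva–Kania.

## 1. Introduction

Let $K\subset\mathbb R^N$ be a convex body, $o$ an interior point, and $2\le k<N$. If all $k$-dimensional sections of $K$ through $o$ are *affinely* equivalent, then $K$ is an ellipsoid. This is the geometric form of Banach's isometric conjecture.

It was proved for $k=2$ by Auerbach, Mazur and Ulam [AMU] and for even $k$ by Gromov [G]. Further cases were settled in [BHJM] and [IMN]. Montejano [Mo] reduced the affine statement to the centrally symmetric one, which Lu and Yang [LY] completed in 2026. Acuaviva and Kania [AK] extended their method to star bodies and to complex and quaternionic spaces; see also [D].

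In Problem 84 of the Scottish Book [SB], Auerbach asked, for convex surfaces in $\mathbb R^3$, whether "affinely" can be replaced by "projectively". The question is recalled in [Z, §2.3]. I know of no earlier solution in any dimension.

**Theorem A.** *Let $K\subset\mathbb R^N$ be a convex body, $o\in\operatorname{int}K$, and $2\le k<N$. If all $k$-dimensional sections of $K$ through $o$ are projectively equivalent, then $K$ is an ellipsoid.*

There are two difficulties beyond the affine case. The projective symmetry group of a section may be non-compact, so the usual normalisation by covariance is unavailable. Also, the equivalences need respect neither $o$ nor any hyperplane at infinity.

Our second theorem removes the common point. Let $\Sigma=S^{N-1}$. A *full family* for $K$ is a family of hyperplanes
$$H_u=\{x:x\cdot u=\delta(u)\},\qquad u\in\Sigma,$$
where $\delta$ is continuous and every $H_u$ meets $\operatorname{int}K$. One example is the family of supporting hyperplanes of a convex body contained in $\operatorname{int}K$.

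**Theorem B.** *Let $K\subset\mathbb R^N$, $N\ge3$, be a convex body. If its sections by the hyperplanes of a full family are all affinely equivalent, then $K$ is an ellipsoid. If $N$ is odd, projective equivalence suffices.*

Bianchi and Gruber [BG] proved this when the sections are assumed to be ellipsoids. For odd $N$, the affine statement follows from their theorem and the classical topological argument [G, Ma]. The new cases are the affine statement for every even $N$ and the projective statement for every odd $N$. The proofs in [LY, AK] depend on homogeneity about a common point, so they do not cover full families.

Both theorems rest on the central idea of [LY, AK]. The maps from a model body onto the sections form a principal bundle. For even $N$, this bundle becomes trivial after pull-back by a map of non-zero degree. We use the resulting family in two ways:

- It sweeps each boundary point of the model over all of $\partial K$. Regularity at one point of $\partial K$ therefore gives regularity of every section everywhere.
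- Through the signed degree formula, it gives polynomial equations for the sections.

Theorem A also needs a rigidity argument that locates the projective centres of the sections.

## 2. Results used

Besides textbook facts, we use the following.

**(E1)** ([LY]; [AK, Theorem 4.1].) Let $N\ge4$ be even. Let $p:\mathbb R^N\to[0,\infty)$ be Lipschitz, positively homogeneous, and positive off $0$. If the central hyperplane sections of $\{p\le1\}$ are linearly equivalent, then $p^2$ is a quadratic form.

**(E2)** ([BG, Theorem 1].) If $N\ge3$ and all sections of a convex body by a full family are ellipsoids, then the body is an ellipsoid. The case $\delta=0$ is classical.

**(E3)** (Benzécri [Bz].) The group $PGL_{n+1}(\mathbb R)$ acts properly on the space of pairs $(T,y)$, where $T\subset\mathbb{RP}^n$ is a projective image of a convex body and $y\in\operatorname{int}T$. This space carries the Hausdorff topology.

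**(E4)** (Benoist [Bt, Théorème 1.4]; see [PS, Theorem 1.1].) Let $Y\subset\mathbb{CP}^N$ be an irreducible hypersurface. The hyperplanes $H$ for which $Y\cap H$ is not irreducible form a constructible set of dimension at most $2$.

**(E5)** (Signed degree formula [FG, Theorem 5.27].) Let $\Omega\subset\mathbb R^N$ be bounded and open with null boundary. For Lipschitz $\Theta:\mathbb R^N\to\mathbb R^N$ and continuous $\psi$,
$$\int_\Omega\psi(\Theta)\det\nabla\Theta=\int\psi(v)\deg(\Theta,\Omega,v)\,dv .$$

## 3. The bundle of section maps

Put $n=N-1\ge2$. Fix a full family and write $K_u=K\cap H_u$. We treat the affine and projective cases together, and let $\mathcal G$ be the affine or projective group of $\mathbb R^n$ accordingly.

Assume that every $K_u$ is equivalent to a convex body $S\subset\mathbb R^n$. Let $G\subset\mathcal G$ be the stabiliser of $S$, a closed subgroup. Let $\mathcal P_u$ be the set of equivalences from $S$ onto $K_u$. The group $G$ acts simply transitively on each $\mathcal P_u$.

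Give $\Sigma$ the metric
$$\operatorname{dist}(u,v)=|u-v|+|\delta(u)-\delta(v)|,$$
which induces its usual topology.

**Lemma 1.** *Every $A_0\in\mathcal P_{u_0}$ extends to a map $u\mapsto A_u\in\mathcal P_u$, defined near $u_0$ and Lipschitz for $\operatorname{dist}$. In particular, $\mathcal P=\bigsqcup\mathcal P_u$ is a principal $G$-bundle over $\Sigma$.*

*Proof.* Let $J_u$ be the orthogonal projection $H_u\to H_{u_0}$ followed by $A_0^{-1}$. For $u$ near $u_0$, the set $S_u=J_uK_u$ is a convex body in the orbit $\mathcal GS$, and $S_{u_0}=S$. The hyperplanes $H_u$ meet a fixed compact subset of $\operatorname{int}K$, so $u\mapsto S_u$ is Lipschitz in the Hausdorff metric.

Regard the Lie algebra of $\mathcal G$ as a space of vector fields. Let $\mathfrak m$ be a linear complement to the Lie algebra of $G$, and let $s=\dim\mathfrak m$. For $\psi\in C_c^\infty(\mathbb R^n)$,
$$\frac{d}{dt}\Big|_{t=0}\int_{\exp(tX)S}\psi=\int_S\operatorname{div}(\psi X).$$
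If this vanishes for every $\psi$, then $X\cdot\nabla1_S=0$ as a distribution, so the flow of $X$ preserves $S$. We can therefore choose $\psi_1,\dots,\psi_s$ such that, with $M(T)=(\int_T\psi_i)_{i\le s}$, the map $X\mapsto M(\exp(X)S)$ from $\mathfrak m$ to $\mathbb R^s$ has invertible derivative at $0$.

By change of variables, $M(\exp(X)S_u)$ is smooth in $X$, and it and its $X$-derivatives are Lipschitz in $u$. The implicit function theorem gives a Lipschitz map $u\mapsto X(u)$ on a connected neighbourhood of $u_0$, with $X(u_0)=0$, such that
$$T_u=\exp(X(u))S_u\quad\text{satisfies}\quad M(T_u)=M(S).$$
We may assume that the $X$-derivative remains invertible at $X(u)$.

Now give $\mathcal GS=\mathcal G/G$ its structure of a second countable $s$-manifold. By the invertibility just noted, $M$ is a local diffeomorphism at each $T_u$. Thus each $T_u$ is an isolated point of $M^{-1}(M(S))$, and there are only countably many such points.

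The map $u\mapsto T_u$ is continuous in the Hausdorff metric, and a countable connected metric space is a point. Hence $T_u=S$ for all $u$. Take $A_u=J_u^{-1}\exp(-X(u))$. ∎

If $G'\subset G$ is compact, we can change the model so that
$$0\in\operatorname{int}S,\qquad G'\subset O(n).\tag{1}$$
In the affine case, use the centroid and an invariant inner product. In the projective case, lift $G'$ to linear maps of determinant $\pm1$ preserving the cone over $S$. Then average an interior vector of the cone, a functional positive on the cone, and an inner product.

When $0\in\operatorname{int}S$ and $A\in\mathcal P_u$, write $L_A:\mathbb R^n\to u^\perp$ for the derivative of $A$ at $0$.

The next lemma adapts classical arguments: those of Gromov and Mani in (a), and of Montejano in (b).

**Lemma 2.**

(a) *If $N$ is odd, then $S$ is an ellipsoid.*

(b) *Let $N$ be even, $0\in\operatorname{int}S$, and $w\ne0$. Then there are $u\in\Sigma$, $A\in\mathcal P_u$ and $A'\in\mathcal P_{-u}$ such that $L_Aw$ and $L_{A'}w$ have opposite directions.*

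*Proof.* Let $U=\{u\in\Sigma:u_1>-1/2\}$ and $\chi(u)=\max(u_1+1/4,0)$. Since $U$ is contractible, there are continuous sections $A^+$ over $U$ and $A^-$ over $-U$. For non-zero $w,w'$, define a continuous tangent field on $\Sigma$ by
$$V(u)=\chi(u)L_{A_u^+}w+\chi(-u)L_{A_u^-}w' .$$
At a zero of $V$, both coefficients are positive and the two vectors have opposite directions.

(a) Since $\Sigma$ is simply connected, $\mathcal P$ reduces to the identity component $G^\circ$. It reduces further to a maximal compact subgroup $G'$ of $G^\circ$, because $G^\circ/G'$ is contractible. Arrange (1), and take $A^\pm$ in this reduction.

The sphere $\Sigma$ has even dimension, so $V$ has a zero. For any unit vectors $w,w'$, this gives $g\in G'$ with $gw=-w'$. Thus $G'$ is transitive on $S^{n-1}$, and the model is a ball.

(b) Take $w'=w$ and $A^-_u=A^+_{-u}$. Although $A_u^-$ now belongs to $\mathcal P_{-u}$, its derivative still has range $u^\perp$. So $V$ is a tangent field with $V(-u)=V(u)$.

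If $V$ had no zero, then $V/|V|$ would be homotopic to the identity. It would also factor through $\mathbb{RP}^{N-1}$ and so have even degree. This is impossible. ∎

Lemma 2(a) and (E2) prove Theorem B for odd $N$. In particular, they answer Auerbach's question in $\mathbb R^3$.

For Theorem A it suffices to treat $N=k+1$. Indeed, once all $(k+1)$-dimensional sections through $o$ are ellipsoids, (E2) applies inductively to the higher-dimensional ones.

**From now on, $N\ge4$ is even.**

## 4. A family of non-zero degree, and regularity

**Lemma 3.** *There are a smooth map $\varphi:\Sigma\to\Sigma$ of degree $D\ge1$ and a continuous family $z\mapsto A_z\in\mathcal P_{\varphi(z)}$. For any such family and any $y\in\partial S$, the map $z\mapsto A_zy$ has degree $D$ about each interior point of $K$. In particular, it maps $\Sigma$ onto $\partial K$.*

*Proof.* The construction is that of [LY] and [AK, Lemma 4.3]. Reduce $\mathcal P$ to $G^\circ$. The reduced bundle is classified by an element of $\pi_{N-2}(G^\circ)$. This group is finite by Serre's theorem, since $G^\circ$ is homotopy equivalent to a compact Lie group and $N-2$ is positive and even. Pull-back by a map of degree $D$ multiplies the class by $D$. For a suitable $D\ge1$, the pull-back is therefore trivial.

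Fix $y_0\in\operatorname{int}S$. The non-zero vector $A_zy-A_zy_0$ is orthogonal to $\varphi(z)$. Its direction is thus homotopic to $\varphi$ and has degree $D$. Moving $A_zy_0$ along a segment to a fixed interior point of $K$ does not change this degree. ∎

For $x\in\mathbb R^N$, put $e_x(u)=x\cdot u-\delta(u)$. Every $H_u$ meets $\operatorname{int}K$, so an outer unit normal $\nu$ at $x\in\partial K$ satisfies
$$e_x(\nu)>0>e_x(-\nu).\tag{2}$$

**Lemma 4.**

(a) *$\partial S$ is $C^2$, with positive definite second fundamental form.*

(b) *$\partial K$ is $C^1$.*

(c) *Either $G$ is compact or $S$ is an ellipsoid.*

*Proof.* (a) Let $p_K$ be the gauge of $K$ about an interior point. By Alexandrov's theorem and homogeneity, there are $x_0\in\partial K$ and a polynomial $q$ of degree at most two such that
$$p_K(x)-1=q(x)+o(|x-x_0|^2).$$
For each $y\in\partial S$, use Lemma 3 to choose $z$ with $A_zy=x_0$, and put $q_y=q\circ A_z$.

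The family $(A_z)$ is compact. Hence the functions $q_y$ are uniformly bounded in $C^3$ near $S$, and
$$q_y(y')=o(|y'-y|^2)\qquad(y'\in\partial S),\tag{3}$$
uniformly in $y$. The vector $\nabla q_y(y)$ is an outer normal to $S$ at $y$. It is non-zero because $H_{\varphi(z)}$ meets $\operatorname{int}K$. Its length is bounded below, by compactness of $\{(z,y):A_zy=x_0\}$.

Write $\partial S$ locally as the graph of a convex Lipschitz function $h$. The vertical component of $\nabla q_y(y)$ is then bounded away from zero. Taylor expansion in (3) first gives $h(t+\tau)-h(t)=b_t\cdot\tau+O(|\tau|^2)$. Substituting this back into (3) gives
$$h(t+\tau)=h(t)+b_t\cdot\tau+B_t(\tau)+o(|\tau|^2),$$
uniformly in $t$, with quadratic forms $B_t$. So the second difference quotients of $h$ converge uniformly. The distributional Hessian of $h$ is therefore continuous, and $h\in C^2$.

Next let $x_1\in\partial K$ be a point farthest from the origin. Every section through $x_1$ lies in a Euclidean ball touching it at $x_1$, so its second fundamental form there is positive definite. This property is projectively invariant. Lemma 3 transfers it to every point of $\partial S$.

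(b) Suppose that $x\in\partial K$ has two distinct outer unit normals $\nu,\nu'$. By (2), the zero set of $e_x$ separates $\Sigma$. Since $N\ge4$, this set is not contained in the great circle through $\nu,\nu'$. Choose a zero $u$ outside that circle. The projections of $\nu,\nu'$ onto $u^\perp$ are independent outer normals to $K_u$ at $x$. This contradicts (a).

(c) This is the standard rescaling argument; compare [Bz, SM]. Suppose $G$ is non-compact, and fix $y_0\in\operatorname{int}S$. By (E3), there are $g_j\in G$ such that the distance $\varepsilon_j$ from $g_jy_0$ to $\partial S$ tends to $0$.

Let $T_j$ be the affine map that moves a nearest boundary point to $0$, stretches normally by $\varepsilon_j^{-1}$ and tangentially by $\varepsilon_j^{-1/2}$, and normalises the second fundamental form. By (a), the bodies $T_jS$ lie in a fixed paraboloid and converge locally to $\{y_n\ge|y'|^2\}$. They therefore converge in $\mathbb{RP}^n$ to a projective ball. Moreover, $T_jg_jy_0=(0,\dots,0,1)$.

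By (E3), a subsequence of $T_jg_j$ converges. Its limit maps $S$ onto that ball. ∎

## 5. Proof of Theorem A

Here $o=0$ and $\delta=0$. By (E2), it suffices to show that $S$ is an ellipsoid. **Suppose it is not.**

By Lemma 4(c), $G$ is compact. Arrange (1) with $G'=G$. Since $\mathcal P_{-u}=\mathcal P_u$, Lemma 2(b) gives $-w\in Gw$ for every $w$. Hence $S=-S$.

Define the *projective centre* of $K_u$ by
$$c(u)=A(0),\qquad A\in\mathcal P_u.$$
This is independent of $A$, lies in $u^\perp$, and is Lipschitz in $u$ by Lemma 1. We shall prove that $c\equiv0$.

### Step 1. Symmetries modulo quadratic forms

Let $p$ be the norm with unit ball $S$, and put $\Phi=p^2/2$. By Lemma 4(a), $\Phi$ is $C^2$ off the origin and has Lipschitz gradient. Consider the closed group
$$\Gamma=\{g\in GL_n(\mathbb R):\Phi\circ g-\Phi\text{ is a quadratic form}\}.$$
Its Lie algebra is
$$\mathfrak h=\{R:\ y\mapsto\nabla\Phi(y)\cdot Ry\text{ is a quadratic form}\}.$$

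We claim that $\Gamma$ is compact. Put
$$\omega(v)=\sup_y|\Phi(y+v)+\Phi(y-v)-2\Phi(y)-2\Phi(v)|.$$
Quadratic forms satisfy the parallelogram law, so $\omega$ is $\Gamma$-invariant. It is also lower semicontinuous, homogeneous of degree two, and at most $C|v|^2$.

Suppose $\omega(v)=0$ for some $v\ne0$. Then the sequence $j\mapsto\Phi(y+jv)$ has constant second difference $2\Phi(v)$. For every integer $j\ge1$, this gives
$$2\Phi(y)=j^2\big(\Phi(v+y/j)+\Phi(v-y/j)-2\Phi(v)\big).$$
As $j\to\infty$, the right side tends to $\nabla^2\Phi(v)(y,y)$. So $\Phi$ is quadratic, contrary to assumption.

Thus $\omega(v)$ is comparable to $|v|^2$, and $\Gamma$ is compact. Choose coordinates in which $\Gamma\subset O(n)$. Then
$$\mathfrak h\subsetneq\mathfrak{so}(n).\tag{4}$$
Indeed, if $SO(n)\subset\Gamma$, averaging shows that $\Phi$ differs from a multiple of $|y|^2$ by a quadratic form.

### Step 2. Differentiating the equivalences

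Take a Lipschitz local section $u\mapsto A_u$ and put $m(u)=A_u^{-1}(0)$. Let $u_0$ be a point where the section is differentiable and $c(u_0)\ne0$. Then $m:=m(u_0)\ne0$.

Choose projective coordinates $(y,t)\in\mathbb R^n\times\mathbb R$ near $K_{u_0}$ in which $A_{u_0}y=(y,0)$. In these coordinates, $o=(m,0)$ and $c(u_0)=(0,0)$. The nearby hyperplanes through $o$ are
$$t=\lambda\cdot(y-m),$$
and $\lambda\in\mathbb R^n$ is a smooth coordinate on $\Sigma$ near $u_0$. We can write
$$A_uy=\big(B_\lambda y,\ \lambda\cdot(B_\lambda y-m)\big),\tag{5}$$
where $B_\lambda$ is projective and $B_0=\mathrm{id}$. The derivative of $B$ at $0$ in direction $\lambda$ is a projective vector field
$$X_\lambda(y)=v_\lambda+R_\lambda y+(b_\lambda\cdot y)y,$$
which depends linearly on $\lambda$.

For $y\in\partial S$, put $\xi=\nabla\Phi(y)$, so that $\xi\cdot y=1$. The $C^1$ hypersurface $\partial K$ is transversal to $\{t=0\}$. It therefore has a normal of the form $(\xi,-\gamma(y))$ at $(y,0)$. Differentiating the condition $A_uy\in\partial K$ gives
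$$\xi\cdot v_\lambda+\xi\cdot R_\lambda y+b_\lambda\cdot y=\gamma(y)\,\lambda\cdot(y-m).$$
Let $\gamma_+$ and $\gamma_-$ be the even and odd parts of $\gamma$. Since $\xi$ is odd in $y$, the equation splits into
$$\xi\cdot v_\lambda+b_\lambda\cdot y=\gamma_+\,\lambda\cdot y-\gamma_-\,\lambda\cdot m,\tag{6}$$
$$\xi\cdot R_\lambda y=\gamma_-\,\lambda\cdot y-\gamma_+\,\lambda\cdot m.\tag{7}$$

Define linear maps
$$W_{\lambda\mu}y=(\mu\cdot y)v_\lambda-(\lambda\cdot y)v_\mu.$$
For $\lambda,\mu\in m^\perp$, eliminating $\gamma_+$ from (6) gives
$$\nabla\Phi(y)\cdot W_{\lambda\mu}y=(\lambda\cdot y)(b_\mu\cdot y)-(\mu\cdot y)(b_\lambda\cdot y).$$
By homogeneity this holds for all $y$. Hence $W_{\lambda\mu}\in\mathfrak h$, and $W_{\lambda\mu}$ is skew by (4). Skewness means
$$(\mu\cdot y)(v_\lambda\cdot y)=(\lambda\cdot y)(v_\mu\cdot y)\quad\text{for all }y.$$
Since $\dim m^\perp\ge2$, unique factorisation gives a number $\kappa=\kappa(u_0)$ such that
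$$v_\lambda=\kappa\lambda\qquad(\lambda\in m^\perp).\tag{8}$$

### Step 3. The number $\kappa$ vanishes almost everywhere

Suppose $\kappa(u_0)\ne0$. Then the maps $W_{\lambda\mu}$ with $\lambda,\mu\in m^\perp$ span $\mathfrak{so}(m^\perp)$. This is a maximal subalgebra of $\mathfrak{so}(n)$, because the quotient is the irreducible module $m^\perp$. By (4), $\mathfrak h=\mathfrak{so}(m^\perp)$. Thus the line $\ell=\mathbb Rm$ is the common kernel of $\mathfrak h$. In particular, $\ell$ *depends only on $S$*.

Take $\mu=m/|m|^2$ and $\lambda\in m^\perp$. Equation (6) for $\mu$ reads
$$\gamma_-=\gamma_+\,\mu\cdot y-\xi\cdot v_\mu-b_\mu\cdot y .$$
Multiply by $\lambda\cdot y$, and use (6) and (7) for $\lambda$. We obtain
$$\xi\cdot R_\lambda y=(\mu\cdot y)(\xi\cdot v_\lambda+b_\lambda\cdot y)-(\lambda\cdot y)(\xi\cdot v_\mu+b_\mu\cdot y).$$
Therefore $R_\lambda-W_{\lambda\mu}\in\mathfrak h$, and so $R_\lambda m=W_{\lambda\mu}m=v_\lambda$. It follows that
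$$X_\lambda(m)=2\kappa\lambda+(b_\lambda\cdot m)m .$$

By (5), $m(u)=B_\lambda^{-1}m$. Its derivative in direction $\lambda$ is $-X_\lambda(m)$. So the component of $m(u)$ orthogonal to $\ell$ vanishes at $u_0$ but has non-zero derivative there.

A Lipschitz map has zero derivative almost everywhere on its zero set. Since $\ell$ is fixed, the points with $\kappa\ne0$ form a null set.

### Step 4. All centres equal $o$

By (5), the derivative of $c$ in direction $\lambda$ is $(v_\lambda,-\lambda\cdot m)$ in our coordinates. When $\kappa=0$, it vanishes for $\lambda\in m^\perp$. These values of $\lambda$ parametrise the hyperplanes containing $c(u_0)$.

Return to the original coordinates, and let $\Lambda$ be a Lipschitz constant for $c$. By Rademacher's theorem and Step 3, for almost every $u$ with $c(u)\ne0$,
$$|dc(u)\eta|\le\Lambda\,\frac{|\eta\cdot c(u)|}{|c(u)|}\qquad(\eta\in u^\perp).\tag{9}$$

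Suppose $c_0=c(u_0)\ne0$ at some point $u_0$, where differentiability is no longer assumed. For almost every $u$, and every $\eta\perp u,c_0$ with $|\eta|\le1$, we have
$$|dc(u)\eta|\le C|c(u)-c_0|,\qquad C=2\Lambda/|c_0|.\tag{10}$$
This follows from (9) when $|c(u)|\ge|c_0|/2$, and from the Lipschitz bound otherwise.

Let $w$ be a unit vector orthogonal to $u_0$ and $c_0$. Let $O_t$ be the rotation through angle $t$ in the plane spanned by $u_0,w$. The curves $t\mapsto O_tu$ have velocity orthogonal to $c_0$ and of length at most $1$. By Fubini's theorem, for almost every $u$, (10) holds at $O_tu$ for almost every $t$. Gronwall's inequality then gives
$$|c(O_tu)-c_0|\le e^{C|t|}|c(u)-c_0|.$$
By continuity this holds for every $u$. Taking $u=u_0$ and varying $w$, we conclude that
$$c=c_0\quad\text{on }\Sigma\cap c_0^\perp.$$

The open set $\{c\ne0\}$ contains a point $u_1\notin c_0^\perp$. Put $c_1=c(u_1)$. Since $c_1\perp u_1$, we have $c_1\ne c_0$. The same argument gives $c=c_1$ on $\Sigma\cap c_1^\perp$. These two great spheres intersect, which is a contradiction. Hence $c\equiv0$.

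### Step 5. Conclusion

Every $A\in\mathcal P_u$ now sends $0$ to $0$. It therefore has the form $Ay=Ly/(1+\beta\cdot y)$, where $L:\mathbb R^n\to u^\perp$ is a linear isomorphism and the denominator is positive on $S$.

Let $p_K$ be the gauge of $K$ about $0$. For $y\in\partial S$ we have $p_K(\pm Ly)=1\pm\beta\cdot y$. Hence the norm
$$\|x\|=\tfrac12\big(p_K(x)+p_K(-x)\big)$$
satisfies $\|Ly\|=p(y)$. All central hyperplane sections of its unit ball are thus linearly equivalent to $S$. By (E1), $S$ is an ellipsoid. This contradiction proves Theorem A. ∎

## 6. Proof of Theorem B for even $N$

The equivalences are now affine, so $G$ is compact. Arrange (1) with $G'=G$, and write $A_zy=a_z+L_zy$ for the family of Lemma 3. We first show that $\partial K$ is algebraic, and then determine its equation.

### Step 1. The boundary of $S$ lies in an algebraic hypersurface

Choose $R>1+\max|\delta|$ and put
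$$\Omega=\{tz:z\in\Sigma,\ 0\le t<R+\delta(\varphi(z))\}.$$
The boundary $\partial\Omega$ is a continuous radial graph, so it is a null set. Identify it radially with $\Sigma$.

At $x\in\partial\Omega$ we have $\varphi(z)=\varphi(x/|x|)$ and $\delta(\varphi(z))=|x|-R$. Both are Lipschitz functions of $x$, although $\delta$ is merely continuous. By Lemma 1, the pulled-back bundle over $\partial\Omega$ has a Lipschitz local section through each of its points.

We may take the global family to be Lipschitz on $\partial\Omega$; compare [AK, Lemma 4.4]. Choose a finite cover with Lipschitz sections $A^i$ uniformly close to the given family, and a subordinate Lipschitz partition of unity $(\chi_i)$. The transition maps $t_{ij}=(A^i)^{-1}A^j\in G$ are close to the identity. Let $\pi$ be the nearest-point retraction onto $G$ in the space of matrices. Near $G$ it is smooth and commutes with left multiplication by $G$. Hence
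$$A^i\,\pi\Big(\sum_j\chi_jt_{ij}\Big)$$
is independent of $i$ and defines a Lipschitz global section.

Extend $a$ and $L$ from $\partial\Omega$ to Lipschitz maps on $\mathbb R^N$. After composing with a nearest-point projection, we may assume that $a$ takes values in the compact convex set
$$K'=\operatorname{conv}\{a_z:z\in\Sigma\}\subset\operatorname{int}K.$$
Put $\Theta_y(x)=a(x)+L(x)y$. For each polynomial $\psi$, the function
$$I_\psi(y)=\int_\Omega\psi(\Theta_y)\det\nabla\Theta_y$$
is a polynomial in $y$.

For $y\in\partial S$, the map $\Theta_y$ sends $\partial\Omega$ into $\partial K$. Its degree is $D$ at interior points of $K$, by Lemma 3, and $0$ outside $K$. So (E5) gives
$$I_\psi(y)=D\int_K\psi\qquad(y\in\partial S).$$
On the other hand, $I_\psi(0)$ is the integral of $\psi$ against a fixed finite signed measure supported in $K'$. By the Weierstrass theorem, $I_\psi(0)\ne D\int_K\psi$ for some $\psi$. Thus a non-zero polynomial, say of degree $d_0$, vanishes on $\partial S$.

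Consequently, every two-dimensional plane meeting $\operatorname{int}S$ cuts $\partial S$ in a subset of an algebraic curve of degree at most $d_0$. For a generic plane, restrict the polynomial. For the other planes, take a limit of normalised restrictions. The same statement holds for every $K_u$.

### Step 2. An open piece of $\partial K$ is algebraic

We need an elementary counting lemma.

**Lemma 5.** *Let $\mathcal W$ be a finite-dimensional space of continuous functions on an open box in $\mathbb R^n$. Suppose that its restriction to every axis-parallel segment has dimension at most $r$. Then its restriction to some open sub-box has dimension at most $r^n$.*

*Proof.* Use induction on $n$; the case $n=1$ is clear. Write the box as $I\times B$. Choose $b_0\in B$ for which the restriction to $I\times\{b_0\}$ has maximal dimension $r'\le r$. Choose $s_1,\dots,s_{r'}\in I$ such that the evaluations at $(s_i,b_0)$ are independent.

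The evaluations at $(s_i,b)$ remain independent for $b$ near $b_0$. By maximality, they determine the restriction to $I\times\{b\}$. Apply the induction hypothesis to the slices $\{s_i\}\times B$ in turn, shrinking $B$ within this neighbourhood each time. On the resulting box the dimension is at most $r'r^{n-1}$. ∎

Let $\nu(x)$ be the outer unit normal to $\partial K$. By (2) and compactness, there is $\varepsilon>0$ with the following property.

> $(*)$ Let $x\in\partial K$ and $|x'-x|<\varepsilon$. Let $\nu'\in\Sigma$ satisfy $|\nu'-\nu(x)|<\varepsilon$. Then every line or two-dimensional plane through $x'$ orthogonal to $\nu'$ lies in some $H_u$.

Indeed, the unit vectors orthogonal to such a flat form a connected sphere, because $N\ge4$. The function $e_{x'}$ has opposite signs at $\pm\nu'$, so it has a zero on that sphere.

Fix $x\in\partial K$ and a basis $w_1,\dots,w_n$ of its tangent space. Put $w=w_1+\dots+w_n+\eta\nu(x)$ with $\eta>0$. For small $\eta$, each plane $\operatorname{span}(w_i,w)$ is orthogonal to a unit vector within $\varepsilon$ of $\nu(x)$.

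Since $w$ is transversal to $\partial K$ at $x$, the boundary near $x$ is a $C^1$ graph
$$t\mapsto x+\sum t_iw_i+h(t)w$$
over a small box. Each coordinate curve lies in a two-dimensional plane that meets $\operatorname{int}K$. By $(*)$, that plane lies in some $H_u$. By Step 1, the coordinate curve lies in a plane algebraic curve of degree at most $d_0$.

Polynomials of degree at most $M$ on $\mathbb R^N$ therefore restrict to a space of dimension at most $d_0(M+1)$ on each coordinate curve. For large $M$,
$$\binom{M+N}{N}>\big(d_0(M+1)\big)^{N-1}.$$
By Lemma 5, some non-zero polynomial vanishes on a non-empty open subset of $\partial K$.

### Step 3. Compatible equations for $K$ and $S$

Let $F$ have least degree $d$ among the non-zero real polynomials that vanish on some non-empty open subset of $\partial K$.

Then $F$ is irreducible over $\mathbb C$. Otherwise a proper factor, and hence its real and imaginary parts, would vanish on a smaller open set. By minimality, $\nabla F$ is also non-zero at some point $x_0$ of the open set. So $\partial K$ is real analytic near $x_0$.

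Every $H_u$ through $x_0$ is transversal to $\partial K$. Lemma 3 now shows that $\partial S$ is real analytic everywhere. Since $\partial S$ is connected, a polynomial vanishing on a non-empty open subset of $\partial K_u$ vanishes on all of $\partial K_u$.

By $(*)$ and Lemma 4(b), there is $\varepsilon'>0$ such that any two points of $\partial K$ at distance less than $\varepsilon'$ lie in a common $H_u$. Thus, if $F$ vanishes on an open subset of $\partial K$, it vanishes on the $\varepsilon'$-neighbourhood of that set in $\partial K$. Hence $F$ vanishes on all of $\partial K$.

Apply (E4) to the projective closure of $\{F=0\}$. The real exceptional hyperplanes lie in a real algebraic set of dimension at most $2$. The map $u\mapsto H_u$ is continuous and locally injective, and $\dim\Sigma\ge3$. So $H_u$ is non-exceptional for a dense set of $u$.

For such $u$ and any $A\in\mathcal P_u$, the polynomial $F\circ A$ has degree $d$ and is a constant times a power of an irreducible polynomial vanishing on $\partial S$. That irreducible polynomial is unique up to a scalar, since $\partial S$ is a real hypersurface. Thus there is a fixed real polynomial $f$ of degree $d$ with
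$$F\circ A=\sigma(A)f.\tag{11}$$
By Lemma 1 and continuity, (11) holds for all $A\in\mathcal P$. The continuous function $\sigma$ never vanishes, because $F$ is irreducible and $d>1$.

### Step 4. The leading term

Write $F_j$ and $f_j$ for the homogeneous parts of degree $j$. By (11),
$$F_d(L_Ay)=\sigma(A)f_d(y).$$
For $y\ne0$, the vector $L_zy$ is orthogonal to $\varphi(z)$. So the map
$$z\mapsto L_zy/|L_zy|\quad\text{has degree }D\text{ and is onto }\Sigma.\tag{12}$$
Since $F_d\not\equiv0$, it follows that $f_d(y)\ne0$, and then that $F_d$ has no zero on $\Sigma$. In particular, $d$ is even. After changing signs, both $F_d$ and $f_d$ are positive off the origin, and $\sigma>0$.

The central hyperplane sections of $\{F_d\le1\}$ are all linearly equivalent to $\{f_d\le1\}$. This star body is not known to be convex, but (E1), in the form proved in [AK], applies to $F_d^{1/d}$. So $F_d$ is a power of a positive definite quadratic form.

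Make linear changes of coordinates so that $F_d=|x|^d$ and $f_d=|y|^d$. A full family remains full after reparametrisation by its new unit normals, so Lemmas 2 and 3 and (12) remain available. Each $A\in\mathcal P_u$ now has the form $Ay=a+rQy$, where $r>0$ and $Q$ is a linear isometry onto $u^\perp$. Equation (11) becomes
$$F(a+rQy)=r^df(y).\tag{13}$$

### Step 5. The lower terms

The terms of degree $d-1$ in (13) give
$$F_{d-1}(Qy)+d\,(a\cdot Qy)=rf_{d-1}(y)\qquad(|y|=1).\tag{14}$$
Let $\theta_u$ be the restriction of $F_{d-1}$ to $\Sigma\cap u^\perp$, minus its $L^2$-projection onto the linear functions. Define $\theta$ from $f_{d-1}$ on $S^{n-1}$ in the same way. Then $\theta_u=\theta_{-u}$ is an odd function, and (14) gives $\theta_u(Qy)=r\theta(y)$.

Fix a unit vector $y$. Lemma 2(b) gives $A\in\mathcal P_u$ and $A'\in\mathcal P_{-u}$ with $Q'y=-Qy$. Hence $r\theta(y)=-r'\theta(y)$, and so $\theta(y)=0$.

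Thus $f_{d-1}(y)/|y|^{d-2}$ is linear. Likewise $F_{d-1}(x)/|x|^{d-2}$ is linear on every hyperplane through $0$, and hence is linear. By translating both origins, we can arrange that $F_{d-1}=0$ and $f_{d-1}=0$. This does not affect $r$ or $Q$. Now (14) gives $a\cdot Qy=0$, so
$$|a+rQy|^2=|a|^2+r^2|y|^2.\tag{15}$$

Suppose some $F_j$ is non-constant on $\Sigma$, and take the largest such $j$. The higher parts of $F$ form a polynomial in $|x|^2$. By (15), the terms of degree $j$ in (13) give
$$r^jF_j(Qy)+\beta(A)=r^df_j(y)\qquad(|y|=1),\tag{16}$$
where $\beta(A)$ does not depend on $y$.

We finish with an extremal argument in the spirit of Schneider [S]. Let $y_0$ maximise $f_j$ on $S^{n-1}$. By (12), choose $A$ such that $Qy_0$ minimises $F_j$ on $\Sigma$. By (16), $y_0$ also minimises $f_j$. So $f_j$ is constant on $S^{n-1}$. Then (16) makes $F_j$ constant on every $\Sigma\cap u^\perp$, and hence on $\Sigma$. This is a contradiction.

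Therefore $F$ is a polynomial in $|x|^2$. The connected set $\partial K$ lies in a single sphere, so $K$ is a ball in the present coordinates. ∎

## 7. Consequences

**Corollary.** *Let $K\subset\mathbb R^N$ be a convex body with $0\in\operatorname{int}K$, and let $2\le k<N$. Each of the following conditions implies that $K$ is an ellipsoid.*

1. *All orthogonal projections of $K$ onto $k$-dimensional subspaces are projectively equivalent.*
2. *$K$ is strictly convex, and its $k$-dimensional sections through $0$ are isometric in the Hilbert metric.*
3. *There is a continuous $\rho:\Sigma\to(0,\infty)$, with $\rho(u)u\notin K$ for all $u$, such that the support cones of $K$ with apexes $\rho(u)u$ are equivalent under $GL_N(\mathbb R)$. For odd $N$, affine equivalence of the cones suffices.*

*Proof.* (1) The polars of the projections are the central sections of $K^\circ$. Projectively equivalent bodies have projectively equivalent polars. Apply Theorem A to $K^\circ$.

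(2) The geodesics of a strictly convex Hilbert geometry are its chords. An isometry between two sections therefore maps chords to chords and is projective; see [H]. Apply Theorem A.

(3) The hyperplanes $\{\xi:\xi\cdot u=1/\rho(u)\}$ form a full family for $K^\circ$. Let $C_x$ be the support cone with apex $x=\rho(u)u$. Its polar is the pyramid with apex $0$ and base $K^\circ\cap\{\xi\cdot x=1\}$. A linear equivalence of support cones maps apex to apex, so it induces an affine equivalence of these bases. The cone over the base is polar to $C_x-x$, so an affine equivalence of support cones induces a projective equivalence of the bases. Apply Theorem B. ∎

Part 2 is Banach's conjecture for strictly convex Hilbert geometries: the only example is hyperbolic space. Part 3 answers [MJV, Problem 2] for the group $GL_N(\mathbb R)$ when the apexes lie on a star-shaped hypersurface surrounding $K$.

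One case is not settled here: *projective* equivalence for a *non-central* full family in *even* dimension.
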